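\documentclass[letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tw}{Tw}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tbar}{\overline{\mathcal{T}}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Weil-Petersson geodesics do not spiral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We follow a Weil-Petersson geodesic until it pinches a multicurve, and prove that the Fenchel-Nielsen twist coordinates around the pinched curves converge. This answers a question of Wolpert. Together with the initial velocity, the limiting twists classify the geodesics issuing from a noded surface. We also compute how much a geodesic twists when it narrowly misses such a surface, and deduce that the lengths of the closed geodesics in moduli space form a well-ordered set.
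\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be an oriented surface of finite type whose Teichm\"uller space $\T$ has complex dimension $d\geq 1$, and let us travel along a geodesic for the Weil-Petersson metric on $\T$. This metric is incomplete, so the trip can end after a finite time. When it does, the curves in some multicurve $E$ have been pinched, and the geodesic converges to a point $Y$ in the stratum $\T(E)$ of surfaces with nodes along $E$. Extend $E$ to a pants decomposition, and let $\ell_\alpha$ and $\theta_\alpha$ be the Fenchel-Nielsen length and twist of a curve $\alpha$, with the twist counted in full turns.

A full turn around a curve of length $\ell$ costs only about $\ell^{3/2}$ in distance, so a path of finite length can turn infinitely many times on its way to $Y$. Wolpert asked whether a geodesic can spiral in this manner, or whether $\theta_\alpha$ must stay bounded \cite[\S 3]{Perspectives}. With this question in view, Fortier Bourque proved that twists converge along the paths obtained by conformal grafting, extending an unpublished result of Judge on Strebel rays \cite{FB}. We answer the question itself, for all surfaces and all multicurves.

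\begin{thm}\label{no spiral}
Along any Weil-Petersson geodesic in $\T$ which converges to a point of $\T(E)$, the twist $\theta_\alpha$ has a finite limit for every $\alpha\in E$.
\end{thm}

These limits are exactly what is needed to tell the geodesics apart. For $\alpha\in E$ put $r_\alpha=\sqrt{2\pi\ell_\alpha}$, and let $y$ denote the Fenchel-Nielsen coordinates of the remaining curves, which are coordinates on $\T(E)$. Say that a geodesic $\gamma$ of constant speed \emph{issues from} $Y$ if $\gamma(0)=Y$ and $\gamma(t)\in\T$ for $t>0$. Its \emph{initial data} is the triple
$$
(a,\theta,v)=\lim_{t\to 0}\big(\dot r(t),\theta(t),\dot y(t)\big),
$$
where $r$ and $\theta$ are indexed by $E$.

\begin{thm}\label{polar}
Let $Y\in\T(E)$ and $\mathcal D_Y=(\R_{>0})^E\times\R^E\times T_Y\T(E)$.
\begin{enumerate}
\item Every geodesic issuing from $Y$ has initial data in $\mathcal D_Y$ and speed $\sqrt{|a|^2+|v|^2}$. Along it, $r$, $\theta$ and $y$ are smooth up to $t=0$.
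\item Every point of $\mathcal D_Y$ is the initial data of exactly one maximal geodesic $\gamma$ issuing from $Y$.
\item The map $\exp_Y(a,\theta,v)=\gamma(1)$ is a diffeomorphism from an open subset of $\mathcal D_Y$ onto $\T$.
\end{enumerate}
\end{thm}

This is a Cartan-Hadamard theorem for the singular points of the completion. Wolpert showed that the Alexandrov tangent cone at $Y$ records only the pair $(a,v)$ \cite{Behavior}. We now see that each direction pointing into $\T$ is shared by a family of geodesics parametrized by $\R^E$. It also follows that the distance to a noded surface is a smooth function on all of $\T$.

Geodesics do twist a lot when they come close to a stratum without hitting it. The amount is governed by the constant
$$
\kappa=\frac{2\pi^{3/2}\,\Gamma(5/6)}{\Gamma(1/3)}=4.69\ldots,
$$
whatever the surface, the curve and the angle of approach.

\begin{thm}\label{miss}
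Let $\gamma_n:[-T,T]\to\T$ be geodesics of unit speed such that $\gamma_n(-t)\to\exp_Y(ta,\theta^-,tv)$ for $0<t\leq T$. For $\alpha\in E$, let $\ell_{\alpha,n}$ be the minimum of $\ell_\alpha$ along $\gamma_n$. There are signs such that, if $\theta_n\in\R^E$ is defined by
$$
\theta_{\alpha,n}=\theta^-_\alpha\pm\kappa/\ell_{\alpha,n},
$$
then the distance between $\gamma_n(t)$ and $\exp_Y(ta,\theta_n,-tv)$ goes to zero for all small $t>0$.
\end{thm}

In other words, the geodesic is reflected like a billiard ball, and it makes $\kappa/\ell_{\alpha,n}+o(1)$ turns around $\alpha$ as it bounces. This has a consequence for the closed geodesics in moduli space, whose lengths are the translation lengths of pseudo-Anosov mapping classes. We write $\Tw_E^N$ for the product of Dehn twists about the curves of $E$ with exponents $N\in\Z^E$.

\begin{thm}\label{spectrum}
Let $\phi_n$ be pairwise non-conjugate pseudo-Anosov classes with bounded translation lengths $L_n$. After passing to a subsequence and conjugating,
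$$
\phi_n=\Tw_{E_1}^{N_{1,n}}\cdots\Tw_{E_k}^{N_{k,n}}\phi
$$
for a fixed mapping class $\phi$ and non-empty multicurves $E_1,\dots,E_k$ with $k\geq1$. All the exponents go to infinity in absolute value, and there are positive numbers $L$ and $a_{j,\alpha}$ such that
$$
L_n=L-\Big(\sqrt{2\kappa^3/\pi}+o(1)\Big)\sum_{j=1}^k\sum_{\alpha\in E_j}\frac{a_{j,\alpha}}{\sqrt{|N_{j,n,\alpha}|}}.
$$
In particular, the set of pseudo-Anosov translation lengths is well-ordered, and each length is attained by finitely many conjugacy classes.
\end{thm}

Here $L$ is the length of a closed billiard path, and the $a_{j,\alpha}$ are its normal speeds at the bounces. Translation length is comparable to the volume of the mapping torus \cite{Brock}. Theorem \ref{spectrum} is the counterpart of the J{\o}rgensen-Thurston theorem on the set of volumes \cite{Thurston} and of the Neumann-Zagier formula for Dehn filling \cite{NZ}.

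The behavior of the metric near a stratum has been studied in \cite{Masur,DW,Yamada,Completion}, and that of its connection in \cite{Behavior,Connection}. Full asymptotic expansions were obtained by Mazzeo and Swoboda \cite{MS} and by Melrose and Zhu \cite{MZ}, who showed that in plumbing coordinates the metric is rotation invariant to infinite order. Proposition \ref{metric} below is a statement of the same kind. We need it in Fenchel-Nielsen coordinates, so we give a direct proof based on conformal grafting. The resulting Clairaut relation drives all four theorems. Approximate Clairaut relations were used for cusp excursions when $d=1$ in \cite{BMMW}. For isolated cuspidal singularities, the exponential map was studied in \cite{GG} and the winding of nearby geodesics in \cite{GL}.

Wolpert proved that geodesics of bounded length subconverge to broken geodesics modulo Dehn twists \cite[Proposition 23]{Completion}, and Modami related large twisting to short curves qualitatively \cite{Modami}. The last sentence of Theorem \ref{spectrum} can also be approached through Wolpert's result, although we have not seen it stated.

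We recall some background in the next section. In sections \ref{grafting} and \ref{equations} we derive the geodesic equations near a noded surface. The remaining sections prove the four theorems in order.

\section{Fenchel-Nielsen coordinates and the completion}

Let $F$ be a pants decomposition containing the non-empty multicurve $E$. For $\alpha\in F$, let $\tau_\alpha$ be the signed distance along $\alpha$ between the feet of two seams on opposite sides, lifted to a real function on $\T$, so that $\theta_\alpha=\tau_\alpha/\ell_\alpha$. We take $y=(\ell_\beta,\tau_\beta)_{\beta\in F\setminus E}$, and otherwise write $\ell$ and $\theta$ for vectors indexed by $E$. The class $\Tw^N=\Tw_E^N$ adds $N$ to $\theta$.

The Weil-Petersson metric is K\"ahler and has negative curvature. We normalize it so that Wolpert's formula \cite{Form} for the K\"ahler form reads
\begin{equation}\label{form}
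\omega=\frac12\sum_{\alpha\in F}d\ell_\alpha\wedge d\tau_\alpha .
\end{equation}
Length functions are strictly convex along geodesics \cite{Nielsen}.

The following facts can be found in \cite{DW,Yamada,Completion}. The completion $\Tbar$ of $\T$ is the augmented Teichm\"uller space, and its quotient $\Mbar$ by the mapping class group is compact. A sequence converges to the point $Y\in\T(E)$ with coordinates $y_0$ if and only if $\ell\to0$ and $y\to y_0$. The space $\Tbar$ is $\mathrm{CAT}(0)$, so local geodesics are minimizing and any two points are joined by a unique geodesic. The geodesic from $Y$ to a point of $\T$ lies in $\T$ except for its initial point. Every pseudo-Anosov class translates along a geodesic in $\T$, called its axis.

Finally, we need the complex structure at the boundary \cite{HK}. The quotient of a neighborhood of $Y$ in $\Tbar$ by the twists $\Tw^N$ is a complex manifold. It has holomorphic coordinates $Z_1,\dots,Z_{d-|E|}$ and $(W_\alpha)_{\alpha\in E}$ such that $W_\alpha=0$ exactly where $\ell_\alpha=0$, and the $Z_j$ restrict to holomorphic coordinates on $\T(E)$. A path from $X$ to $\Tw^NX$ in this neighborhood winds $\pm N_\alpha$ times around $W_\alpha=0$.

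We fix $Y\in \T(E)$, with coordinates $y_0$, until the last section. Smooth always means $C^\infty$ up to the boundary.

\section{Surfaces with short curves are grafted}\label{grafting}

In this section we compare Fenchel-Nielsen coordinates with holomorphic ones. For $\alpha\in E$, let
$$
q_\alpha=\exp\big(2\pi i\theta_\alpha-2\pi^2/\ell_\alpha\big),
$$
and write $\ell^2=(\ell_\alpha^2)_{\alpha\in E}$. Our goal is the following.

\begin{lem}\label{holomorphic}
Near $Y$, each of the functions $Z_j$ and $\log(W_\alpha/q_\alpha)$ can be written as $f(\ell^2,y,q)$, where $f$ is smooth near $(0,y_0,0)$.
\end{lem}

The relation between hyperbolic collars and plumbing used below is classical \cite{Universal}, and the regular dependence of the thick part on $\ell$ is in the spirit of \cite{Wolf}.

\subsection*{Collars}

Let $\alpha$ be a curve of the pants decomposition with length $\ell\leq1/2$, and choose one of its sides. By the collar lemma \cite[Chapter 4]{Buser}, there is a conformal coordinate $z=x+ih\in\Co/\Z$, defined for $1\leq h\leq \pi/\ell-1$, in which the hyperbolic metric is
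$$
\frac{\ell\,|dz|}{\sin(\ell h)} .
$$
The geodesic is the circle $h=\pi/2\ell$. The chosen side is $h<\pi/2\ell$, and its seams lie on $x\in\frac12\Z$. For $\ell=0$ we get the coordinate in a cusp, with metric $|dz|/h$. The coordinates $z^+$ and $z^-$ for the two sides of $\alpha$ satisfy
\begin{equation}\label{glue}
z^++z^-=\theta_\alpha+i\pi/\ell_\alpha .
\end{equation}
This fixes the origin and the direction of the twist. The direction agrees with the one in \eqref{form}, since the opposite sign would make the metric computed in section \ref{equations} negative on a plane.

\subsection*{Grafting}

Let $\mathcal B$ be the open unit ball in the Banach space of bounded Beltrami differentials on $Y$ which vanish on the regions $\{h>1\}$ in the cusps. Let $\nu\in\mathcal B$, and let $\zeta\in\Co^E$ have $\im\zeta_\alpha>4$ for all $\alpha$. We construct a point $Y(\nu,\zeta)\in\T$ by changing the complex structure of $Y$ by $\nu$ and joining the two cusps at each node $\alpha$ by the rule $z^++z^-=\zeta_\alpha$. Equivalently, we remove $\{h>2\}$ from both cusps and graft in a cylinder of modulus $\im\zeta_\alpha-4$ with a rotation by $\re\zeta_\alpha$. The marking is chosen continuously, so that $Y(\nu,\zeta+N)=\Tw^NY(\nu,\zeta)$.

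The map $(\nu,\zeta)\mapsto Y(\nu,\zeta)$ is holomorphic, because $\zeta$ can be varied by an affine stretch of the cylinders whose Beltrami coefficient is holomorphic in $\zeta$. Moreover, $Y(\nu,\zeta)\to Y$ as $\nu\to0$ and all $\im\zeta_\alpha\to\infty$. For $\nu=0$ and $\re\zeta=0$ this is \cite[Proposition 1.1]{FB}. Up to Dehn twists, the general case differs from that one by a quasiconformal map with dilatation close to $1$, which multiplies all lengths by factors close to $1$.

\begin{lem}\label{core}
There is a smooth map $\nu$ with values in $\mathcal B$, defined near $(0,y_0)$ and vanishing there, such that the surface with Fenchel-Nielsen coordinates $(\ell,\theta,y)$ is
$$
Y\big(\nu(\ell^2,y),\ \theta+i\pi/\ell\big).
$$
\end{lem}

\begin{proof}
Cut the surface into right-angled hexagons along the geodesics of $F$ and the seams. At each end of a hexagon which corresponds to a curve of $E$ or to a puncture, remove the region $\{h>2\}$. What remains is a compact hexagon with right angles. Three of its sides lie on seams. Each of the others is half of a geodesic in $F\setminus E$ or half of a circle $\{h=2\}$. In the second case, it has length $\ell/(2\sin2\ell)$ and constant geodesic curvature $\cos2\ell$, and both are smooth functions of $\ell^2$.

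Suppose that a pair of pants has boundary lengths $\ell_1,\ell_2,\ell_3$, and let $c_i=\cosh(\ell_i/2)$. By the hexagon formula \cite[Theorem 2.4.1]{Buser}, the length $\delta$ of the seam between the first two boundaries satisfies
$$
e^{\delta}\sinh(\ell_1/2)\sinh(\ell_2/2)=c_1c_2+c_3+\sqrt{c_1^2+c_2^2+c_3^2+2c_1c_2c_3-1}.
$$
The right side is a smooth positive function of the $\ell_i^2$. Truncating at the $i$-th end subtracts $\log\cot\ell_i$ from $\delta$, and $\tan\ell/\sinh(\ell/2)$ is a smooth positive function of $\ell^2$ near zero. Hence the length of each truncated seam is a smooth function of $(\ell^2,y)$, including at cusps.

We can therefore place the truncated hexagons in the hyperbolic plane so that their sides vary smoothly with $(\ell^2,y)$. The coordinate $z$ on each strip $\{1\leq h\leq2\}$ varies smoothly too, since the expression of the metric in that coordinate does. Choose a smooth family of diffeomorphisms from the truncated hexagons of $Y$ to these, equal to the identity at $(0,y_0)$. We can require that they be the identity in the coordinate $z$ on the strips, have constant speed along the geodesics of $F\setminus E$, and be the same for the two hexagons in each pair of pants. After adding a shear near each $\beta\in F\setminus E$ to account for the change in $\tau_\beta$, they fit together continuously. Extend them by the identity in the coordinate $z$ at the punctures of $S$.

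Let $\nu(\ell^2,y)$ be the Beltrami coefficient of the resulting map, extended by zero. It does not depend on $\theta$. The rest of the surface consists of the collars, which are attached according to \eqref{glue}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{holomorphic}]
Put $q_\alpha=e^{2\pi i\zeta_\alpha}$. The values of $Z_j$ and $W_\alpha$ at $Y(\nu,\zeta)$ are bounded holomorphic functions of $(\nu,q)$ on $\{\|\nu\|<\varepsilon\}\times\{0<|q_\alpha|<\varepsilon\}^E$, for some $\varepsilon>0$. By Riemann's theorem and Cauchy's formula, they extend holomorphically across the hyperplanes $q_\alpha=0$.

For fixed $\nu$, the function $W_\alpha$ has no zeros off these hyperplanes, so it is a monomial in $q$ times a function without zeros. The winding numbers show that the monomial is $q_\alpha$. Thus $\log(W_\alpha/q_\alpha)$ is also holomorphic in $(\nu,q)$ near the origin. Now substitute $\nu=\nu(\ell^2,y)$ and $\zeta=\theta+i\pi/\ell$.
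\end{proof}

\section{The geodesic equations near a noded surface}\label{equations}

To remove some constants, we put $\vartheta_\alpha=\theta_\alpha/4\pi^2$. Then
$$
\omega=\sum_{\alpha\in E}r_\alpha^3\,dr_\alpha\wedge d\vartheta_\alpha+\frac12\sum_{\beta\in F\setminus E}d\ell_\beta\wedge d\tau_\beta
\quad\text{and}\quad
q_\alpha=\exp\big(8\pi^3i\vartheta_\alpha-4\pi^3/r_\alpha^2\big).
$$
We work on the region
$$
V=\{(r,\vartheta,y):0\leq r_\alpha\leq\varepsilon,\ \vartheta\in\R^E,\ |y-y_0|\leq\varepsilon\}
$$
for a small $\varepsilon>0$. It parametrizes a neighborhood of $Y$ in $\Tbar$, in which the curves outside $E$ have length bounded below.

\subsection*{The metric}

Call a smooth function $f$ on $V$ \emph{tame} if it is invariant under the twists $\Tw^N$ and if, for every $\alpha\in E$,
\begin{itemize}
\item $\partial f/\partial r_\alpha$ is divisible by $r_\alpha^2$;
\item $\partial f/\partial\vartheta_\alpha$ is divisible by every power of $r_\alpha$.
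\end{itemize}
Divisible means that the quotient is smooth. By the chain rule, a smooth function of tame functions is tame. In particular, tame functions form a ring $\A$. It contains $y$, $r_\alpha^3$, $\ell_\alpha^2$, and $q_\alpha/r_\alpha^k$ for every $k$.

\begin{prop}\label{metric}
If $\varepsilon$ is small, then in the coframe $(dr_\alpha,\ r_\alpha^3d\vartheta_\alpha,\ dy)$ the matrix of the Weil-Petersson metric and its inverse have tame entries and are positive definite on $V$. For each $\alpha\in E$, their two rows and two columns indexed by $\alpha$ agree with those of the identity matrix modulo $r_\alpha^3\A$. At $r=0$, the remaining block of the metric is the Weil-Petersson metric of $\T(E)$.
\end{prop}

\begin{proof}
Let $f$ be a smooth function of $(\ell^2,y,q)$. Since $\ell_\alpha^2=r_\alpha^4/4\pi^2$, the chain rule gives
$$
\frac{\partial f}{\partial r_\alpha}\in r_\alpha^3\A,\qquad
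\frac1{r_\alpha^3}\frac{\partial f}{\partial\vartheta_\alpha}\in r_\alpha^3\A,\qquad
\frac{\partial f}{\partial y}\in\A .
$$
By Lemma \ref{holomorphic}, this applies to $Z_j$ and to $U_\alpha=\log(W_\alpha/q_\alpha)/8\pi^3$. A basis for the forms of type $(1,0)$ is given by the $dZ_j$ and the forms
$$
\frac{r_\alpha^3}{8\pi^3}\,d\log W_\alpha=dr_\alpha+ir_\alpha^3d\vartheta_\alpha+r_\alpha^3dU_\alpha .
$$
Let $\Phi$ be the matrix which expresses their real and imaginary parts in our coframe. Its entries are tame, and its rows and columns indexed by $\alpha$ agree with those of the identity modulo $r_\alpha^3\A$. At $r=0$, the remaining block is the Jacobian of the change of coordinates from $y$ to $Z$ on $\T(E)$. As $V$ is compact modulo twists, $\Phi$ is invertible over $\A$ when $\varepsilon$ is small.

The complex structure has matrix $J=\Phi^{-1}J_0\Phi$, where $J_0$ is the standard one, and the metric is $\omega(\cdot,J\cdot)$. The matrix of $\omega$ in our coframe is constant, with a standard block for each $\alpha$. Computing in the ring $\A/r_\alpha^3\A$ gives the congruences. At $r=0$, the remaining block is built from the complex structure of $\T(E)$ and from formula \eqref{form} for $\T(E)$. This proves the last assertion, and positivity follows for small $\varepsilon$.
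\end{proof}

\subsection*{Hamilton's equations}

Write a covector as $\sum(u_\alpha\,dr_\alpha+M_\alpha\,d\vartheta_\alpha)+\eta\cdot dy$. Its components in our coframe are $\xi=(u,m,\eta)$, where $m_\alpha=M_\alpha/r_\alpha^3$. Let $H(r,\vartheta,y,\xi)$ be half of its squared norm.

\begin{lem}\label{hamilton}
The geodesic equations in $V$ have the form
\begin{align*}
\dot r_\alpha&=u_\alpha+r_\alpha^3B_\alpha, &
\dot u_\alpha&=3m_\alpha^2/r_\alpha+r_\alpha^2C_\alpha,\\
\dot\vartheta_\alpha&=M_\alpha/r_\alpha^6+A_\alpha, &
\dot M_\alpha&=r_\alpha^8D_\alpha,\\
\dot y&=H_\eta, & \dot\eta&=-H_y .
\end{align*}
Here $A_\alpha$, $B_\alpha$, $H_\eta$ are linear in $\xi$ and $C_\alpha$, $D_\alpha$, $H_y$ are quadratic in $\xi$, with smooth twist-invariant coefficients on $V$.
\end{lem}

\begin{proof}
By Proposition \ref{metric}, we have $H_{u_\alpha}=u_\alpha+r_\alpha^3B_\alpha$ and $H_{m_\alpha}=m_\alpha+r_\alpha^3A_\alpha$. The momenta conjugate to $(r,\vartheta,y)$ are $(u,M,\eta)$, so
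$$
\dot r_\alpha=H_{u_\alpha},\quad
\dot\vartheta_\alpha=\frac{H_{m_\alpha}}{r_\alpha^3},\quad
\dot u_\alpha=-H_{r_\alpha}+\frac{3m_\alpha}{r_\alpha}H_{m_\alpha},\quad
\dot M_\alpha=-H_{\vartheta_\alpha}.
$$
By tameness, $H_{r_\alpha}$ is divisible by $r_\alpha^2$ and $H_{\vartheta_\alpha}$ by $r_\alpha^8$.
\end{proof}

Along a geodesic of bounded speed, $\xi$ is bounded and so are all these terms. The equation for $M_\alpha$ is our Clairaut relation. Its error is controlled by $r_\alpha$ alone, however long the other curves of $E$ are compared with $\alpha$.

\section{Convergence of twist coordinates}

\begin{proof}[Proof of Theorem \ref{no spiral}]
Reverse the geodesic so that it issues from $Y$, and restrict it to an interval $(0,T]$ on which it stays in $V$. The function $\ell_\alpha$ is positive and convex and tends to zero at $t=0$. It is therefore increasing, and so is $r_\alpha$. Since $m_\alpha$ is bounded, $M_\alpha=r_\alpha^3m_\alpha$ tends to zero at $t=0$. Integrating the Clairaut relation gives
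\begin{equation}\label{momentum}
M_\alpha(t)=\int_0^t r_\alpha^8D_\alpha\,ds=O\big(t\,r_\alpha(t)^8\big).
\end{equation}
Hence $\dot\vartheta_\alpha=M_\alpha/r_\alpha^6+A_\alpha$ is bounded, and $\vartheta_\alpha$ has a limit as $t\to0$.
\end{proof}

\begin{remark}
Together with Lemma \ref{core}, this shows that the end of the geodesic is obtained by conformal grafting from a relatively compact family of surfaces, as envisaged in \cite[\S 1]{FB}. The theorem also covers geodesics inside a stratum, since strata are products of Teichm\"uller spaces.
\end{remark}

The rest of the initial data exists as well. The positivity of $a$ is due to Wolpert \cite{Behavior}.

\begin{lem}\label{data}
Every geodesic issuing from $Y$ has initial data in $\mathcal D_Y$. As $t\to0$, the covector $\xi$ tends to $(a,0,\eta_0)$, where $\eta_0$ is dual to $v$. The speed is $\sqrt{|a|^2+|v|^2}$.
\end{lem}

\begin{proof}
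By \eqref{momentum} we have $m_\alpha=O(r_\alpha^5)$, so $\dot u_\alpha=O(r_\alpha^2)$. Also $\dot\eta$ is bounded. Thus $\xi$ has a limit $(a,0,\eta_0)$. Then $\dot r\to a$, and $\dot y$ tends to the vector $v$ dual to $\eta_0$ by Proposition \ref{metric}. The formula for the speed follows.

Clearly $a_\alpha\geq0$. If $a_\alpha=0$, then $f=r_\alpha+|u_\alpha|$ vanishes at $t=0$ and satisfies $|\dot f|=O(f)$. By Gr\"onwall's inequality $r_\alpha$ vanishes identically, which is a contradiction.
\end{proof}

\section{Polar coordinates}

To prove Theorem \ref{polar}, we solve the geodesic equations starting at the singular point. Consider a geodesic $\gamma:[0,1]\to V$ issuing from $Y$. Let $\vartheta_0$ be the limit of $\vartheta$ at $t=0$, and define new unknowns $\rho,\sigma,\mu$ by
$$
r_\alpha=a_\alpha t\rho_\alpha,\qquad u_\alpha=a_\alpha\sigma_\alpha,\qquad m_\alpha=r_\alpha^3\mu_\alpha .
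$$
By \eqref{momentum} and Lemma \ref{data}, they are continuous on $[0,1]$. With the index $\alpha$ omitted, Lemma \ref{hamilton} becomes
\begin{equation}\label{integral}
\begin{aligned}
\rho(t)&=\frac1t\int_0^t\big(\sigma+a^2s^3\rho^3B\big)\,ds, &
\sigma(t)&=1+a\int_0^ts^2\rho^2\big(3r^3\mu^2+C\big)\,ds,\\
\vartheta(t)&=\vartheta_0+\int_0^t(\mu+A)\,ds, &
\mu(t)&=\frac1{\rho(t)^6}\int_0^t\frac{s^6}{t^6}\,\rho^6r^2D\,ds,\\
y(t)&=y_0+\int_0^tH_\eta\,ds, &
\eta(t)&=\eta_0-\int_0^tH_y\,ds .
\end{aligned}
\end{equation}
Conversely, if all the $a_\alpha$ are positive, then a continuous solution with $\rho>0$ which stays in $V$ gives a geodesic issuing from $Y$ with the prescribed data.

Extend the coefficients smoothly to negative values of $r$, so that the system makes sense for all small $(a,v)$. For $(a,v)=0$ it has the constant solution
\begin{equation}\label{constant}
(\rho,\vartheta,y,\sigma,\mu,\eta)=(1,\vartheta_0,y_0,1,0,0).
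\end{equation}

\begin{lem}\label{implicit}
For $(a,v)$ small and any $\vartheta_0$, the system \eqref{integral} has a unique continuous solution uniformly close to \eqref{constant}, and it depends smoothly on $(a,\vartheta_0,v)$. The map $\Psi(a,\vartheta_0,v)=(r,\vartheta,y)(1)$ has invertible derivative.
\end{lem}

\begin{proof}
The integral operators in \eqref{integral} are bounded on the space of continuous functions on $[0,1]$. Hence the right side is a smooth function of the parameters and the unknowns, where $\rho$ is kept near $1$. Let $\mathcal N$ be its derivative with respect to the unknowns at $(a,v)=0$ and at the solution \eqref{constant}, where $\xi=0$.

When $a=0$, the right sides for $\sigma$ and $\mu$ are constant and the one for $\eta$ is quadratic in $\xi$. These three components of $\mathcal N$ vanish. Since $A$ and $H_\eta$ are linear in $\xi$, the other three components involve only the variations of $\sigma$, $\mu$ and $\eta$. Therefore $\mathcal N^2=0$, and $\mathrm{id}-\mathcal N$ is invertible. The first claim follows from the implicit function theorem, uniformly in $\vartheta_0$ by twist invariance.

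To first order in $(a,v)$, we have $r(1)=a$ and $y(1)=y_0+v$, while $\vartheta(1)-\vartheta_0$ is linear in $(a,v)$. Thus the derivative of $\Psi$ is invertible where $(a,v)=0$, and hence nearby.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polar}]
Replacing $\gamma(t)$ with $\gamma(\delta t)$ multiplies $a$ and $v$ by $\delta$ and leaves $\vartheta_0$ unchanged. So Lemma \ref{implicit} provides a geodesic with any given data in $\mathcal D_Y$. Conversely, let $\gamma$ be any geodesic issuing from $Y$. By \eqref{momentum} and Lemma \ref{data}, the solution of \eqref{integral} associated with $\gamma(\delta t)$ tends uniformly to \eqref{constant} as $\delta\to0$. For small $\delta$ it must be the solution from Lemma \ref{implicit}. Thus $\gamma$ is determined by its data, and
\begin{equation}\label{near zero}
\gamma(t)=\Psi(ta,\vartheta_0,tv)
\end{equation}
whenever $(ta,tv)$ is small. This proves (1) and (2).

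By \eqref{near zero}, the position and velocity of $\gamma$ at a small positive time depend smoothly on the data. From there on, $\gamma$ follows the geodesic flow of $\T$. Hence the domain of $\exp_Y$ is open and $\exp_Y$ is smooth. It is a bijection onto $\T$, because each point of $\T$ is joined to $Y$ by exactly one geodesic, and that geodesic issues from $Y$.

It remains to show that the derivative of $\exp_Y$ is injective. A nonzero variation $(a',\vartheta_0',v')$ of the data gives a Jacobi field $J$ along $\gamma$. For small $t>0$ it equals $d\Psi(ta',\vartheta_0',tv')$, which is nonzero. Since $\Psi(0,\vartheta_0,0)=(0,\vartheta_0,y_0)$, we have $dr(J)=O(t)$, $dy(J)=O(t)$ and $d\vartheta(J)=O(1)$. By Proposition \ref{metric}, $|J(t)|\to0$ as $t\to0$. The function $|J|$ is convex because the curvature is negative, so $J(1)\neq0$.
\end{proof}

\section{Near misses}\label{near misses}

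Fix $\alpha\in E$, omit it from the notation, and consider a geodesic of unit speed in $V$. Put $w=u+im$ and $b=|w|$. Lemma \ref{hamilton} gives $\dot m=-3mu/r+O(r^2)$, and therefore
\begin{equation}\label{rotation}
\dot w=-\frac{3im}{r}\,w+O(r^2),\qquad
\dot b=O(r^2),\qquad
\frac{d}{dt}(ru)=b^2+2m^2+O(r^3).
\end{equation}
We will also need the constant
$$
I=\frac13\int_0^\pi(\sin\psi)^{2/3}\,d\psi=\frac{\kappa}{2\pi}.
$$

Now let $\gamma_n$ be as in Theorem \ref{miss}. We have $\gamma_n(0)\to Y$, and the convergence of $\gamma_n$ for $t<0$ includes the velocities. So for some $\delta>0$ and all large $n$, the geodesic stays in $V$ for $|t|\leq\delta$. On that interval $r=O(|t|)+o(1)$. By \eqref{rotation} and Lemma \ref{data},
\begin{equation}\label{b}
b=a+O(|t|^3)+o(1).
\end{equation}
After shrinking $\delta$, we may assume that $b\geq a/2$ and $\frac{d}{dt}(ru)\geq a^2/5$. Then $r(\pm\delta)$ is bounded below while $r(0)\to0$. Thus $r$ attains its minimum $r_0=\sqrt{2\pi\ell_{\alpha,n}}$ at an interior time $t_n$. It is monotone on either side, by the convexity of $\ell_\alpha$.

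\begin{lem}\label{turns}
For each fixed $t\in(0,\delta]$, we have
$$
\vartheta(t)-\vartheta(-t)=\pm I/r_0^2+O(t)+o(1)
$$
as $n\to\infty$, where the sign is that of $M(t_n)$.
\end{lem}

\begin{proof}
Since $\dot r(t_n)=0$, we have $u(t_n)=O(r_0^3)$. Integrating the lower bound for $\frac{d}{dt}(ru)$ gives
\begin{equation}\label{time}
|t-t_n|=O\big(r(t)\big).
\end{equation}
In particular $t_n\to0$. Let $b_0$ and $M_0$ be the values of $b$ and $M$ at $t_n$, and assume that $M_0>0$, the other case being symmetric. By \eqref{time} and the monotonicity of $r$,
$$
b=b_0+O(r^3),\qquad M=M_0+O(r^9),\qquad M_0=b_0r_0^3\big(1+O(r_0^6)\big).
$$
Where $r\geq\sqrt{r_0}$, this gives $M=O(r^6)$, so $\dot\vartheta$ is bounded there. These times contribute $O(t)$ to the twist.

Consider the remaining interval, on which $r\leq\sqrt{r_0}$. Its length is $O(\sqrt{r_0})$, and on it $M=M_0(1+O(r^3))$. So we can write $w=be^{i\psi}$ with $0<\psi<\pi$, and
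$$
\sin\psi=\frac{M}{br^3}=\frac{r_0^3}{r^3}\big(1+O(r^3)\big).
$$
It follows that $r^{-2}=r_0^{-2}(\sin\psi)^{2/3}+O(r)$. By \eqref{rotation} we have $\dot\psi=-3m/r+O(r^2)$, and in particular $r\dot\psi$ is bounded. Therefore
$$
\dot\vartheta=\frac{m}{r^3}+O(1)=-\frac{\dot\psi}{3r^2}+O(1)=-\frac{(\sin\psi)^{2/3}\,\dot\psi}{3r_0^2}+O(1).
$$
At the two ends of the interval we have $\sin\psi=O(r_0^{3/2})$, with $u<0$ at the first and $u>0$ at the second. So $\psi$ goes from $\pi-O(r_0^{3/2})$ to $O(r_0^{3/2})$. The twist on this interval is
$$
\frac{I+O(r_0^{5/2})}{r_0^2}+O(\sqrt{r_0})=\frac{I}{r_0^2}+O(\sqrt{r_0}). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{miss}]
Take the signs from Lemma \ref{turns}, and note that $4\pi^2I/r_0^2=\kappa/\ell_{\alpha,n}$. It suffices to prove the claim along a further subsequence of any given subsequence. We may thus choose $N_n\in\Z^E$ such that $\theta_n-N_n$ converges to some $\theta^+$.

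For each $t\in(0,\delta]$, the points $\Tw^{-N_n}\gamma_n(t)$ stay in a compact subset of $\T$, by \eqref{time} and Lemma \ref{turns}. After passing to a subsequence, $\Tw^{-N_n}\gamma_n$ converges on $[0,\delta]$ to a geodesic issuing from $Y$. Its limiting twist is $\theta^+$ by Lemma \ref{turns}. Its normal speeds are the $a_\alpha$ by \eqref{b}. Since $\dot\eta$ is uniformly bounded along $\gamma_n$, its tangential velocity is that of the incoming geodesic at time zero, namely $-v$. Thus $\Tw^{-N_n}\gamma_n(t)$ tends to $\exp_Y(ta,\theta^+,-tv)$. So does
$$
\Tw^{-N_n}\exp_Y(ta,\theta_n,-tv)=\exp_Y(ta,\theta_n-N_n,-tv). \qedhere
$$
\end{proof}

\section{Closed geodesics}

Let $\phi_n$ be as in Theorem \ref{spectrum}. Let $\gamma_n:\R\to\T$ be the axis of $\phi_n$, parametrized so that $\gamma_n(t+L_n)=\phi_n\gamma_n(t)$. We may assume that $L_n\to L$, and we will pass to further subsequences freely.

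\subsection*{The limit is a billiard path}

We first show that the axes do not linger near a stratum.

\begin{lem}\label{linger}
There is no sequence of curves $\alpha_n$ such that $\ell_{\alpha_n}(\gamma_n(t))\to0$ for all $t$ in an open interval.
\end{lem}

\begin{proof}
Since $\Mbar$ is compact, there is a $\delta>0$ such that every ball of radius $2\delta$ centered near the boundary lies in a translate of one of finitely many regions $V$. So the estimates \eqref{rotation} hold there with uniform constants.

Suppose that the function $r$ for the curve $\alpha_n$ goes to zero uniformly on an interval of length at most $\delta$. Integrating the last equation in \eqref{rotation} shows that $\int b^2\to0$ on this interval, and then $b\to0$ by the second equation. Since $\frac{d}{dt}(r+b)=O(r+b)$, Gr\"onwall's inequality implies that $r\to0$ for an additional time $\delta$ in both directions. By repeating this, we find that $\ell_{\alpha_n}\circ\gamma_n\to0$ locally uniformly on $\R$.

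For large $n$, the $d+1$ curves $\phi_n^{-j}\alpha_n$ with $0\leq j\leq d$ are then all very short on $\gamma_n(0)$. By the collar lemma they do not cross, so two of them coincide. This is impossible for a pseudo-Anosov class.
\end{proof}

The projections of the axes to $\Mbar$ converge locally uniformly to a path. Near a time at which this path meets the boundary, lift the axes to a region $V$. There each function $\ell_\alpha\circ\gamma_n$ with $\alpha\in E$ converges to a convex function, which has only one zero by Lemma \ref{linger}. Hence the limit path meets the boundary at isolated times. Shift time so that $0$ is not one of them, and let $t_1<\dots<t_k$ be those in $(0,L)$.

After conjugating the $\phi_n$, the axes converge on $[0,t_1]$ to a geodesic which ends in a stratum $\T(E_1)$. By Theorem \ref{miss}, there are exponents $N_{1,n}$ such that $\Tw_{E_1}^{-N_{1,n}}\gamma_n$ converges just after $t_1$, and therefore on $[t_1,t_2]$. We continue in this way, and put
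$$
f_{j,n}=\Tw_{E_1}^{N_{1,n}}\cdots\Tw_{E_j}^{N_{j,n}},
$$
with $f_{0,n}$ the identity. We obtain a broken geodesic $c:[0,L]\to\Tbar$ such that $f_{j,n}^{-1}\gamma_n\to c$ on its $j$-th piece, for $0\leq j\leq k$.

In particular, $f_{k,n}^{-1}\phi_n\gamma_n(0)\to c(L)\in\T$. By proper discontinuity, we may assume that $f_{k,n}^{-1}\phi_n$ is a fixed class $\phi$, and then $c(L)=\phi\,c(0)$. Since the $\phi_n$ are distinct, $k\geq1$.

Let $a_{j,\alpha}>0$ be the normal speeds of $c$ at $t_j$, and let $r_{j,\alpha}\to0$ be the minimum of $r_\alpha$ along $f_{j-1,n}^{-1}\gamma_n$ near that time. By Theorem \ref{miss}, we have $|N_{j,n,\alpha}|=2\pi\kappa/r_{j,\alpha}^2+O(1)$. As $2I\sqrt{2\pi\kappa}=\sqrt{2\kappa^3/\pi}$, the formula in Theorem \ref{spectrum} is equivalent to
\begin{equation}\label{deficit}
L-L_n=\big(2I+o(1)\big)\Sigma_n,\qquad\text{where}\quad\Sigma_n=\sum_{j,\alpha}a_{j,\alpha}r_{j,\alpha}.
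\end{equation}

\subsection*{Cutting corners}

We prove \eqref{deficit} by modifying paths near each bounce. It is convenient to use the energy $\int|\dot c|^2dt$. A path defined for a time $T$ with energy $T+e$ has length at most $T+e/2$.

Suppose that we change only the coordinates $(r_\alpha,\vartheta_\alpha)$ of a path in $V$, during a time $O(r_0)$ in which $r_\alpha=O(r_0)$ and the speeds remain bounded. By Proposition \ref{metric}, the energy changes by the same amount as it would in the model metric
$$
dr^2+r^6d\vartheta^2,
$$
up to $O(r_0^4)$. We can therefore treat the pairs $(j,\alpha)$ one at a time. We write $a=a_{j,\alpha}$ and $r_0=r_{j,\alpha}$.The map $(r,\vartheta)\mapsto(r/r_0,r_0^2\vartheta)$ divides lengths in the model by $r_0$. The model geodesic of unit speed with minimal radius $1$ satisfies $\dot\vartheta=r^{-6}$ and $\dot r^2=1-r^{-6}$. Let $G_K$ be the part of it where $r\leq K$. The substitution $r^{-3}=\sin\psi$ shows that $G_K$ turns through an angle $I-O(K^{-5})$. Since $\frac{d}{dt}(r\dot r)=1+2\dot\vartheta$, its length is $2K-2I+O(K^{-5})$. We will use the following computation twice. If paths of lengths $2K$ and $2K-2I+O(K^{-2})$ are traversed at constant speed in the same time $(2K+O(1))/a$, then their energies differ by
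\begin{equation}\label{energy}
4Ia+O(1/K).
\end{equation}

\begin{lem}\label{upper}
We have $L_n\leq L-(2I+o(1))\Sigma_n$.
\end{lem}

\begin{proof}
Apply $f_{j,n}$ to the $j$-th piece of $c$. Twists about $E_j$ fix $c(t_j)$, so we get a continuous path of unit speed from $c(0)$ to $\phi_nc(0)$.

Fix a large $K$ and consider the times $|t-t_j|\leq Kr_0/a$. In the coordinates $(r_\alpha,\vartheta_\alpha)$, the path has speed $a+o(1)$ at these times, by Lemma \ref{data}. Its endpoints have $r_\alpha=(K+o(1))r_0$, and by Theorem \ref{miss} their angles differ by $\pm I/r_0^2+o(1)$. After rescaling, the endpoints can thus be joined by $G_K$ or its mirror image, followed by a path of length $O(K^{-2})+o(1)$ which makes up the missing angle.

Make this replacement in the same interval of time. By \eqref{energy}, it lowers the energy by $(4I+O(1/K)+o(1))ar_0$. Once this is done for all pairs $(j,\alpha)$, we have a path from $c(0)$ to $\phi_nc(0)$ of length at most $L-(2I+O(1/K)+o(1))\Sigma_n$. This length is at least $L_n$, and $K$ is arbitrary.
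\end{proof}

\begin{lem}\label{lower}
We have $L\leq L_n+(2I+o(1))\Sigma_n$.
\end{lem}

\begin{proof}
Fix a large $K$ and consider the arc of the axis near $t_j$ on which $r_\alpha\leq Kr_0$. Rescale its coordinates $(r_\alpha,\vartheta_\alpha)$ as above, and divide time by $r_0$. At the minimum of $r_\alpha$ we have $w\to\pm ia$. By Lemma \ref{hamilton} and \eqref{rotation}, the rescaled arc converges with its velocity to $G_K$ or its mirror image, traversed at speed $a$.

Replace this arc with the path which goes radially to $r_\alpha=0$ and radially back out in the same time. By \eqref{energy}, the energy increases by $(4I+O(1/K)+o(1))ar_0$. Once this is done for all pairs $(j,\alpha)$, we have a path from $X=\gamma_n(0)$ to $\phi_nX$ of length at most $L_n+(2I+O(1/K)+o(1))\Sigma_n$.

Near time $t_j$, the new path pinches each curve of $f_{j-1,n}E_j$. At the moment when a curve is pinched, we can apply any power of the Dehn twist about it to the rest of the path, without affecting continuity or length. Fix another index $n'$. Doing this for $j=k,\dots,1$ with the exponents $N_{j,n'}-N_{j,n}$ produces a path from $X$ to $\phi_{n'}X$. Its length is at least $L_{n'}$. Now let $n'\to\infty$, and recall that $K$ is arbitrary.
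\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Lemmas \ref{upper} and \ref{lower} give \eqref{deficit}, and hence the formula for $L_n$. Since $\Sigma_n>0$, we have $L_n<L$ for all large $n$ in the subsequence. Therefore no sequence of distinct pseudo-Anosov conjugacy classes has non-increasing translation lengths. This says that the set of lengths is well-ordered and that each length has finite multiplicity.
\end{proof}

\begin{thebibliography}{BMMW}

\bibitem[Bro]{Brock}
J.F. Brock, \emph{Weil-Petersson translation distance and volumes of mapping tori}, Comm. Anal. Geom. \textbf{11} (2003), 987--999.

\bibitem[BMMW]{BMMW}
K.~Burns, H.~Masur, C.~Matheus and A.~Wilkinson, \emph{Rates of mixing for the Weil-Petersson geodesic flow: exponential mixing in exceptional moduli spaces}, Geom. Funct. Anal. \textbf{27} (2017), 240--288.

\bibitem[Bus]{Buser}
P.~Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

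\bibitem[DW]{DW}
G.~Daskalopoulos and R.~Wentworth, \emph{Classification of Weil-Petersson isometries}, Amer. J. Math. \textbf{125} (2003), 941--975.

\bibitem[FB]{FB}
M.~Fortier Bourque, \emph{Conformal grafting and convergence of Fenchel-Nielsen twist coordinates}, arXiv:1409.0218.

\bibitem[GG]{GG}
V.~Grandjean and D.~Grieser, \emph{The exponential map at a cuspidal singularity}, J. Reine Angew. Math. \textbf{736} (2018), 33--67.

\bibitem[GL]{GL}
D.~Grieser and J.O. Lye, \emph{Geodesics orbiting a singularity}, J. Geom. \textbf{115} (2024).

\bibitem[HK]{HK}
J.H. Hubbard and S.~Koch, \emph{An analytic construction of the Deligne-Mumford compactification of the moduli space of curves}, J. Differential Geom. \textbf{98} (2014), 261--313.

\bibitem[Mas]{Masur}
H.~Masur, \emph{The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976), 623--635.

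\bibitem[MS]{MS}
R.~Mazzeo and J.~Swoboda, \emph{Asymptotics of the Weil-Petersson metric}, Int. Math. Res. Not. (2017), 1749--1786.

\bibitem[MZ]{MZ}
R.~Melrose and X.~Zhu, \emph{Boundary behaviour of Weil-Petersson and fiber metrics for Riemann moduli spaces}, Int. Math. Res. Not. (2019), arXiv:1606.01158.

\bibitem[Mod]{Modami}
B.~Modami, \emph{Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces}, J. Topol. Anal. \textbf{7} (2015), 543--676.

\bibitem[NZ]{NZ}
W.D. Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology \textbf{24} (1985), 307--332.

\bibitem[Thu]{Thurston}
W.P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[Wolf]{Wolf}
M.~Wolf, \emph{Infinite energy harmonic maps and degeneration of hyperbolic surfaces in moduli space}, J. Differential Geom. \textbf{33} (1991), 487--539.

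\bibitem[Wol1]{Form}
S.A. Wolpert, \emph{On the Weil-Petersson geometry of the moduli space of curves}, Amer. J. Math. \textbf{107} (1985), 969--997.

\bibitem[Wol2]{Nielsen}
S.A. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. \textbf{25} (1987), 275--296.

\bibitem[Wol3]{Universal}
S.A. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. \textbf{31} (1990), 417--472.

\bibitem[Wol4]{Completion}
S.A. Wolpert, \emph{Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry VIII, International Press, 2003, 357--393.

\bibitem[Wol5]{Perspectives}
S.A. Wolpert, \emph{Weil-Petersson perspectives}, Problems on Mapping Class Groups and Related Topics (B.~Farb, ed.), American Mathematical Society, 2006.

\bibitem[Wol6]{Behavior}
S.A. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. \textbf{79} (2008), 277--334.

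\bibitem[Wol7]{Connection}
S.A. Wolpert, \emph{Extension of the Weil-Petersson connection}, Duke Math. J. \textbf{146} (2009), 281--303.

\bibitem[Yam]{Yamada}
S.~Yamada, \emph{On the geometry of Weil-Petersson completion of Teichm\"uller spaces}, Math. Res. Lett. \textbf{11} (2004), 327--344.

\end{thebibliography}

\end{document}
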